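# Non-uniformly hyperbolic Aubry–Mather sets of analytic twist maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational ω we construct a standard-like twist map, with a trigonometric polynomial of degree four as potential, whose action-minimizing Aubry–Mather set of rotation number ω has a positive Lyapunov exponent but is not uniformly hyperbolic. Such a map occurs in every member of an open set of six-parameter families of potentials. This answers a question of Arnaud in the real-analytic class. The only previous examples are of class $C^1$, and their mechanism is impossible in class $C^{1+\beta}$. The proof adapts Fuhrmann's multiscale construction of sink-source orbits.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. A potential $V\in C^2(\mathbb T)$ defines the exact symplectic twist map
$$f_V(x,r)=(x+r+V'(x),\ r+V'(x))$$
of $\mathbb T\times\mathbb R$. Its lifted orbits are the sequences $(x_n,x_n-x_{n-1})$ with
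$$x_{n+1}+x_{n-1}=g(x_n),\qquad g(x)=2x+V'(x).\tag{1}$$
Its tangent orbits are the sequences $(w_n,w_n-w_{n-1})$, where $w$ is a *Jacobi field*:
$$w_{n+1}+w_{n-1}=g'(x_n)\,w_n.\tag{2}$$
A configuration $(x_n)$ is *minimizing* if no change of finitely many terms lowers the action $\sum \big(\frac12(x_{n+1}-x_n)^2+V(x_n)\big)$. For irrational $\omega$, the minimizing orbits of rotation number $\omega$ carry a unique invariant probability $\mu$. Its support $M$ is the *Aubry–Mather set* of rotation number $\omega$. The Lyapunov exponents of $\mu$ are $\pm\lambda$ with $\lambda\ge0$. We call $M$ *non-uniformly hyperbolic* if $\lambda>0$ but $M$ is not uniformly hyperbolic.

### The problem and previous results

Aubry–Mather sets are uniformly hyperbolic for the standard map at large coupling (Goroff [12]). For a generic twist map they are so for an open dense set of rotation numbers (Le Calvez [14]). Uniform hyperbolicity is equivalent to a phonon gap in the Frenkel–Kontorova chain (Aubry, MacKay and Baesens [6]).

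Arnaud [2] described the geometry that a non-uniformly hyperbolic Aubry–Mather set must have, and asked whether one exists [2, p. 1576]. The question for minimizing measures is Question 5 of her ICM address [1].

The best result so far is due to L. Wang [16, Theorem 7]. For every irrational rotation number he constructs an example for a twist map of class $C^1$. The derivative of that map satisfies no Hölder condition on $M$. This cannot be repaired within his construction, because his set lies on an invariant circle. Arnaud and Berger [3] proved that an irrational invariant circle of a $C^{1+\beta}$ twist map has zero exponents. To my knowledge, the question has remained open in class $C^{1+\beta}$ for every $\beta>0$, and in particular for smooth and analytic maps.

### Results

**Theorem A.** *For every irrational $\omega$ there is a real trigonometric polynomial $V$ of degree $4$ such that the Aubry–Mather set of $f_V$ with rotation number $\omega$ is non-uniformly hyperbolic.*

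We prove a more precise and robust statement. Put
$$U(x)=\sin^2(\pi x)\sin^2(3\pi x).$$
On $\mathbb T$ this function has a zero of order four at $0$, zeros of order two at $1/3$ and $2/3$, and no other zeros.

For $p=(b,c)=(b_1,b_2,b_3,c_0,c_1,c_2)\in P=[-10,10]^6$, let $W_p$ be the trigonometric polynomial of degree at most $3$ with
$$W_p^{(i)}(0)=b_i\quad(i=1,2,3),\qquad W_p(j/3)=c_j\quad(j=0,1,2),\qquad W_p(1/2)=0.$$
It exists, is unique and is linear in $p$, because a nonzero element of this seven-dimensional space has at most six zeros, counted with multiplicity. Write $\|Q\|_{C^4}=\max_{0\le i\le4}\sup|Q^{(i)}|$.

**Theorem B.** *There is an absolute constant $\Lambda_0>2$ with the following property. Let $\Lambda\ge\Lambda_0$, let $p\mapsto Q_p\in C^4(\mathbb T)$ be any continuous map on $P$ with $\|Q_p\|_{C^4}\le1$, and set*
$$V_p=\Lambda U+W_p+Q_p .$$
*For every irrational $\omega$ there is $p\in P$ such that the Aubry–Mather set $M$ of $f=f_{V_p}$ with rotation number $\omega$ is a Cantor set with these properties.*

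1. *There are $\zeta\in M$, a tangent vector $v\neq0$ at $\zeta$ and $C>0$ such that*
$$|Df^n(\zeta)v|\le C\,(2/\Lambda)^{3|n|/4}\qquad\text{for all }n\in\mathbb Z.$$
*In particular, $M$ is not uniformly hyperbolic.*
2. *The Lyapunov exponent satisfies $\lambda\ge\frac34\log(\Lambda/2)$.*

Theorem A is the case $Q_p=0$. There is no arithmetic condition on $\omega$, and $\Lambda_0$ does not depend on $\omega$.

### Method

The orbit in statement 1 is a *sink-source orbit* of the projective action of $Df$. Fuhrmann [11], building on Young [17], Bjerklöv [9] and Jäger [13], constructs such orbits in open sets of families of quasi-periodically forced interval maps. His scheme has three ingredients:

- nested critical regions that recur slowly;
- a tangency whose shape is governed by one derivative at the critical step;
- nested sets of admissible parameters.

We follow this scheme. Our separation conditions (C2) and (C1) are versions of his $(\mathcal F1)$ and $(\mathcal F2)$. His theorem does not apply, however, because the coefficient in (2) is produced by an unknown minimizing orbit. Three further ideas are needed.

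First, a degenerate minimum of the action calls for a cubic tangency instead of a quadratic one. This is the role of the quartic zero of $U$.

Second, the size of a critical region is dictated by the itinerary of the orbit through the wells of $V$, and not by the tangency. We design a three-interval coding of the rotation whose critical regions shrink as fast as we wish.

Third, the actual minimizer must have this itinerary. We arrange this, together with the tangency, by one application of Brouwer's theorem.

Coding orbits by wells is the anti-integrable method of Aubry and Abramovici [4]; see Baesens and MacKay [7] for cantori with several wells. Codings of rotations with abnormally small cylinders appear in Damanik and Lenz [10]. The alternating choice in Section 3 is in the spirit of Khintchine's construction of singular vectors.

## 2. Preliminaries

We use the following classical facts of Aubry–Mather theory [5, 8, 15].

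**(AM1)** Every minimizing configuration has a rotation number $\omega$, and $|x_n-x_m-(n-m)\omega|\le1$ for all $n,m$.

**(AM2)** For irrational $\omega$ there is a nondecreasing right-continuous function $h$, with $h(\theta+1)=h(\theta)+1$, such that $(h(\theta+n\omega))_n$ is minimizing for every $\theta$. The image $\mu$ of Lebesgue measure on $\mathbb T$ under
$$\theta\mapsto\big(h(\theta),\,h(\theta)-h(\theta-\omega)\big)$$
is the only invariant probability carried by the minimizing orbits of rotation number $\omega$. Its support $M$ is a minimal set, and is either a Cantor set or a graph over $\mathbb T$.

For fixed irrational $\omega$, the measure $\mu$ depends weakly continuously on $V\in C^2(\mathbb T)$. Indeed, let $V_i\to V$. By (AM1) the corresponding measures are supported in $\mathbb T\times[\omega-1,\omega+1]$. Limits of their orbits are minimizing for $V$ and have rotation number $\omega$. So every weak limit of these measures is $f_V$-invariant and carried by such orbits, and hence equals $\mu$.

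### Constants

Fix $\rho\in(0,1/12]$ so small that the *wells*
$$J_s=[s/3-\rho,\ s/3+\rho],\qquad s\in\mathbb Z,$$
satisfy $U''\ge2$ on $J_1\cup J_2$ and $U^{(4)}\ge2$ on $J_0$. Then $\pm U'(s/3\pm\rho)>0$ for all $s$. Set
$$\kappa=2/\Lambda,\qquad q=\kappa^{3/4},\qquad K=(\|U\|_{C^4}+1)\Lambda .$$
The norm $\|W_p+Q_p\|_{C^4}$ is bounded by an absolute constant. For $\Lambda$ large, the following therefore hold for all $p\in P$, with $g(x)=2x+V_p'(x)$.

**(G1)** $K\ge6$, $Kq^2\le1/10$, and $|g'|,|g''|,|g'''|\le K-2$ on $\mathbb R$.

**(G2)** $g'\ge2/\kappa$ on $J_s$ for $s\notin3\mathbb Z$, and $g'''\ge3$ on $J_0$.

**(G3)** $\pm V_p'(s/3\pm\rho)\ge2$ for all $s$.

**Lemma 1.** *For $\Lambda$ large and all $p\in P$, every minimizing configuration takes its values in $\bigcup_sJ_s$. If $c_i=10$ and $c_j=-10$ for some $i,j$, then it avoids $J_i+\mathbb Z$.*

*Proof.* By (AM1), $|x_{n+1}+x_{n-1}-2x_n|\le2$. Move $x_n$ by $\xi$, with $|\xi|\le1/2$, to a global minimum of $V_p$. The quadratic part of the action changes by
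$$\xi^2-\xi(x_{n+1}+x_{n-1}-2x_n)\le2 .$$
Hence $V_p(x_n)\le\min V_p+2$, and $\Lambda U(x_n)$ is bounded by an absolute constant.

For $\Lambda$ large, $x_n$ is then so close to some $s/3$ that $x_n\in J_s$ and $|W_p(x_n)-W_p(s/3)|\le1$. If $s\equiv i\pmod3$ and $c_i=10$, this gives $V_p(x_n)\ge8$. If also $c_j=-10$, then $\min V_p\le V_p(j/3)\le-9$, a contradiction. ∎

These requirements determine $\Lambda_0$. From now on, $\Lambda\ge\Lambda_0$, the family $Q_p$ and the irrational number $\omega$ are fixed.

## 3. An itinerary with slow recurrence

Nothing in this section depends on $p$. For real $t$, write $\|t\|=\operatorname{dist}(t,\mathbb Z)$.

We choose integers $m_k,L_k,R_k$ and real numbers $\eta_k,a_k$ for $k\ge0$, and abbreviate
$$d_k=m_{k+2},\qquad \varepsilon_k=\rho K^{-d_k},\qquad \delta_k=2q^{L_k-1}.$$
Start with $m_0=m_1=0$ and $m_2=1$. At step $k$ the numbers $m_0,\dots,m_{k+2}$ are known, and we make three choices in order. Conditions involving the index $-1$ are omitted.

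**(C1)** Choose $L_k>\max(d_k,L_{k-1})$ such that $6\delta_k^{1/3}\le\varepsilon_k$ and
$$\|(L_k+l)\omega\|>2\eta_i\qquad\text{for all }i<k\text{ and all integers }|l|\le L_i .$$

**(C2)** Put $R_k=2^{k+5}L_k$. Choose $\eta_k>0$ such that $\eta_k\le1/R_k$, $\eta_k\le|a_{k-1}|/2$, and
$$\|j\omega\|>2\eta_k\qquad\text{for }0<|j|\le R_k .$$

**(C3)** Choose $m_{k+3}>m_{k+2}$ and $a_k$ such that
$$a_k\equiv(m_{k+3}-m_k)\omega\pmod 1,\qquad 0<(-1)^ka_k\le\eta_k/2 .$$

In (C1), the point $L_k\omega$ has to avoid finitely many closed arcs of total length at most
$$\sum_i4\eta_i(2L_i+1)\le12\sum_i 2^{-i-5}<1 .$$
So (C1) and (C3) can be met, because the forward orbit of the rotation is dense. The $d_k$ increase strictly, and therefore
$$\sum_{j\ge k}\varepsilon_j\le2\varepsilon_k .\tag{3}$$

Define $e_k=a_k+a_{k+3}+a_{k+6}+\cdots$. Since $|a_{k+1}|\le|a_k|/4$, we have $|e_k-a_k|\le|a_k|/63$. Consequently
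$$e_1<e_3<\dots<0<\dots<e_2<e_0,\qquad |e_k|\le\eta_k .$$
The *critical region* $I_k$ is the interval with endpoints $e_k$ and $e_{k+1}$, closed on the left and open on the right. These intervals are nested, $\overline{I_k}\subset[-\eta_k,\eta_k]$, and $\bigcap_kI_k=\{0\}$. The point $e_{k+2}$ cuts $I_k$ into $I_{k+1}$ and $I_k\setminus I_{k+1}$.

By (C3), the point
$$\beta_k=e_k+m_k\omega\in\mathbb T$$
depends only on $k$ modulo $3$. We have $\beta_0=e_0$, $\beta_1=e_1$ and $\beta_2=e_2+\omega$. By (C2), $\beta_2$ has a representative $\beta\in(e_0,1+e_1)$.

Define $S:\mathbb R\to\mathbb Z$ by $S(\theta+1)=S(\theta)+3$ and
$$S=0\ \text{ on }[e_1,e_0),\qquad S=1\ \text{ on }[e_0,\beta),\qquad S=2\ \text{ on }[\beta,1+e_1).$$
Let $\ell_0,\ell_1,\ell_2>0$ be the lengths of these three intervals. Our itinerary is
$$s_n=S(n\omega).$$
Note that $s_0=0$. Since $S$ is nondecreasing, $s_{n+1}-s_n$ lies between $3\lfloor\omega\rfloor$ and $3\lfloor\omega\rfloor+3$. Hence
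$$|s_{n+1}+s_{n-1}-2s_n|\le3 .\tag{4}$$

We call integers *sites*, and intervals of sites are understood as sets of integers.

- A site $n$ is *critical* if $s_n\in3\mathbb Z$, that is, if $n\omega\in I_0$ mod $1$.
- A critical site $n\ne0$ has *level* $k$ if $n\omega\in I_k\setminus I_{k+1}$ mod $1$. Its *block* is $B(n)=(n-L_k,n+L_k)$, which is also said to have level $k$.
- If $n=0$ or $n$ has level $k$, the *$k$-arms* of $n$ are $(n-L_k,n)$ and $(n,n+L_k)$.

**Lemma 2.**

(a) *If $n\neq n'$ and $n\omega,n'\omega\in I_k$ mod $1$, then $|n-n'|>R_k$.*

(b) *If $n$ has level $k$ and $|j|\le L_k$, then $s_{n+j}-s_n=s_j$ if and only if $j\ne d_k$.*

(c) *Let $n=0$ or let $n$ have level $k$. Each $k$-arm of $n$ is a disjoint union of pieces, each of which is a block of level less than $k$ or a single non-critical site. For $0<j<L_k$, at least $3j/4$ of the $j$ sites of the arm nearest to $n$ are single-site pieces.*

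*Proof.* (a) We have $\|(n-n')\omega\|\le2\eta_k$. Apply (C2).

(b) Let $\theta\in I_k\setminus I_{k+1}$ be congruent to $n\omega$. Then $s_{n+j}-s_n=S(\theta+j\omega)$. The function $S(\cdot+j\omega)$ jumps exactly at the points congruent to
$$e_i+(m_i-j)\omega,\qquad i=k,\ k+1,\ k+2 .$$
Here $e_i\in\overline{I_k}$ and $|m_i-j|\le2L_k\le R_k$. By (C2), such a point lies in $\overline{I_k}$ only if $j=m_i$, and it is then $e_i$.

Jumps at the endpoints $e_k,e_{k+1}$ do not affect the restriction of a right-continuous step function to the half-open interval $I_k$. So $S(\cdot+j\omega)$ is constant on $I_k$ if $j\neq d_k$. If $j=d_k$, it takes one value on $I_{k+1}\ni0$ and a different value on $I_k\setminus I_{k+1}\ni\theta$.

(c) Let $n'$ have level $i<k$. Both $n\omega$ and $n'\omega$ lie in $I_i$ mod $1$, so $\|(n-n')\omega\|\le2\eta_i$. By (a), $B(n')$ does not contain $n$. By (C1), it does not contain $n\pm L_k$. Thus $B(n')$ is either contained in a $k$-arm of $n$ or disjoint from $(n-L_k,n+L_k)$.

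Distinct blocks of equal level are disjoint by (a). So any two blocks are nested or disjoint. By (a) again, every critical site of a $k$-arm has level less than $k$. Take as pieces the maximal blocks of level less than $k$ in the arm, together with the remaining sites.

For the count, consider the right arm; the left one is symmetric. A block of level $i<k$ that meets $(n,n+j]$ has its centre in $(n,n+j+L_i)$. These centres and $n$ are pairwise more than $R_i$ apart. If there is such a centre, then $j>R_i-L_i\ge L_i$, so there are at most $2j/R_i$ of them. Hence blocks of level less than $k$ cover at most
$$\sum_i 2L_i\cdot\frac{2j}{R_i}\le\frac j4$$
sites of $(n,n+j]$. ∎

Part (b) says that around a site of level $k$ the itinerary copies the itinerary around $0$ with exactly one defect. That defect will keep the orbit away from the tangency.

## 4. Good intervals

Fix $p\in P$, and let $B=(n_-,n_+)$ be a nonempty finite interval of sites. A *solution on $B$* is a sequence $(y_n)_{n_-\le n\le n_+}$ with $y_n\in J_{s_n}$ that satisfies (1) for $n\in B$. A Jacobi field along it is a sequence $(w_n)_{n_-\le n\le n_+}$ that satisfies (2), with coefficients $g'(y_n)$, for $n\in B$.

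**Definition.** The interval $B$ is *good* if both of the following hold.

- For all boundary values $y_{n_\pm}\in J_{s_{n_\pm}}$ there is exactly one solution on $B$.
- Every Jacobi field along every solution satisfies
$$\max_{n\in B}|w_n|\le\kappa\max(|w_{n_-}|,|w_{n_+}|).$$

If $y\in J_{s_n}$, $y'\in J_{s_{n-1}}$ and $y''\in J_{s_{n+1}}$, then (4) gives $|2y-y'-y''|\le1+4\rho<2$. So (G3) yields
$$\pm\big(g(s_n/3\pm\rho)-y'-y''\big)>0 .\tag{5}$$
In particular, a solution lies in the interior of its well at every site of $B$.

On a good interval, the linearized equation with zero boundary values has only the zero solution. By the implicit function theorem, the solution is a $C^3$ function of its boundary values. Its directional derivatives are Jacobi fields, so its restriction to $B$ is $\kappa$-Lipschitz in the boundary values, for the maximum norms.

On any set of parameters for which $B$ is good, the solution is continuous in $p$, by uniqueness and compactness. So are its derivatives in the boundary values, since they solve invertible linear systems with continuous coefficients.

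**Lemma 3.** *A single non-critical site is good. If $B=(n_-,n_+)$ is the disjoint union of consecutive good intervals $B_1,\dots,B_t$, then $B$ is good, and its Jacobi fields satisfy*
$$\max_{B_i}|w|\le\max\big(\kappa^i|w_{n_-}|,\ \kappa^{t+1-i}|w_{n_+}|\big).\tag{6}$$

*Proof.* The first claim follows from (5) and $g'\ge2/\kappa$.

For the second, fix $y_{n_\pm}$. Given $y\in\prod_{n\in B}J_{s_n}$, replace $y$ on all $B_i$ simultaneously by the solution on $B_i$ whose boundary values are read from $y$. This map is a $\kappa$-contraction, and its fixed points are exactly the solutions on $B$. So there is exactly one solution.

For a Jacobi field, put $N_i=\max_{B_i}|w|$, $N_0=|w_{n_-}|$ and $N_{t+1}=|w_{n_+}|$. Then
$$N_i\le\kappa\max(N_{i-1},N_{i+1})\qquad(1\le i\le t).$$
Suppose $0<N_i\le\kappa N_{i-1}$. If $i>1$, then $N_{i-1}>N_i$ forces $N_{i-1}\le\kappa N_{i-2}$. Continuing gives $N_i\le\kappa^iN_0$. Symmetrically, $0<N_i\le\kappa N_{i+1}$ gives $N_i\le\kappa^{t+1-i}N_{t+1}$. This proves (6), and hence that $B$ is good. ∎

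## 5. The inductive step

Throughout this section, fix $k\ge0$ and a parameter $p$ for which **all blocks of level less than $k$ are good**. For $k=0$ this is no restriction. Write $L=L_k$.

By Lemmas 2(c) and 3, all $k$-arms are good. Consider a $k$-arm of a site $n$. Index its sites by their distance $j$ from $n$, and subtract the integer $s_n/3$ from all positions. This preserves (1), because $g(x+1)=g(x)+2$.

Let $y_j(x,z)$, $0\le j\le L$, be the solution with $y_0=x\in J_0$ and $y_L=z$. The *response* of the arm is
$$F(x,z)=y_1(x,z).$$
The Jacobi field $u_j=\partial_xy_j$ has $u_0=1$ and $u_L=0$. By Lemma 2(c), the piece containing site $j$ has index at least $3j/4$, counting from $n$. In particular there are at least $3(L-1)/4$ pieces. So (6) gives
$$|u_j|\le q^j,\qquad |\partial_zF|\le q^{L-1}=\delta_k/2 .\tag{7}$$

Let $F^-$ and $F^+$ be the responses of the left and right $k$-arms of $0$. By Lemma 2(b), the left arm of a site of level $k$ also has response $F^-$. Its right arm has a response $\tilde F^+$ with the same domain as $F^+$.

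**Lemma 4.**

(a) *Each response satisfies $|\partial_x^iF|\le1$ for $i=1,2,3$.*

(b) *The difference $D=\tilde F^+-F^+$ satisfies, at every point of its domain,*
$$|D|\ge K^{-d_k},\qquad|\partial_xD|\le|D| .$$

*Proof.* Suppose that $w_0=w_L=0$ and
$$w_{j+1}+w_{j-1}-g'(y_j)w_j=\varphi_j\qquad(0<j<L).$$
Multiplying by $u_j$ and summing by parts gives
$$w_1=-\sum_{j=1}^{L-1}\varphi_ju_j .\tag{8}$$
Also, $\sum_{j\ge1}(Kq^2)^j\le1/9$ by (G1).

(a) The case $i=1$ is in (7). For $w=\partial_x^2y$ the source term is $\varphi_j=g''(y_j)u_j^2$. Thus $|\varphi_j|\le1$, and (8) gives
$$|w_1|\le\sum_jKq^{3j}\le1 .$$
The inequality $|w_{j+1}|\le(K-2)|w_j|+|w_{j-1}|+1$ now gives $|\partial_x^2y_j|\le K^{j-1}$ by induction.

For $\partial_x^3y$ the source term is $g'''(y_j)u_j^3+3g''(y_j)u_j\,\partial_x^2y_j$. By (8),
$$|\partial_x^3y_1|\le\sum_{j\ge1}\big(Kq^{4j}+3K^jq^{2j}\big)\le4/9 .$$

(b) Let $y,\tilde y$ be the solutions on the two right arms with the same $(x,z)$, and put $\gamma_j=\tilde y_j-y_j$. Then $\gamma_0=0$ and $\gamma_1=D$. Both sequences satisfy (1), so $|\gamma_{j+1}|\le(K-2)|\gamma_j|+|\gamma_{j-1}|$. Hence
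$$|\gamma_j|\le K^{j-1}|D| .$$
At $j=d_k$ the two solutions lie in different wells, by Lemma 2(b). So $|\gamma_{d_k}|\ge1/3-2\rho\ge1/K$, and $|D|\ge K^{-d_k}$.

Finally, let $\tilde u=\partial_x\tilde y$, which also satisfies (7). The sequence $w=\tilde u-u$ vanishes at $0$ and $L$, and its source term is $(g'(\tilde y_j)-g'(y_j))\tilde u_j$. By (8),
$$|\partial_xD|=|w_1|\le\sum_{j\ge1}K\cdot K^{j-1}|D|\cdot q^{2j}\le|D| .\qquad∎$$

For $x\in J_0$ and $z=(z_-,z_+)\in Z_k:=J_{s_{-L}}\times J_{s_L}$, define
$$G_k(x;z)=g(x)-F^-(x,z_-)-F^+(x,z_+).$$
Its zeros correspond to the solutions on $(-L,L)$ with boundary values $z$. Primes will denote derivatives in $x$. By (G2) and Lemma 4(a),
$$G_k'''\ge1\quad\text{on }J_0 .\tag{9}$$

For a function $\phi$ on $J_0$, write $[\phi]=(\phi(0),\phi'(0),\phi''(0))$, and give $\mathbb R^3$ the maximum norm. With $z^k$ the centre of $Z_k$, put
$$\Psi_k(p)=[G_k(\cdot\,;z^k)] .$$
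Smallness of $\Psi_k(p)$ expresses an approximate cubic tangency at scale $k$.

**Lemma 5.** *For all $z\in Z_k$ we have $\big|[G_k(\cdot\,;z)]-\Psi_k(p)\big|\le\varepsilon_k$. If the blocks of level $k$ are also good, then $|\Psi_{k+1}(p)-\Psi_k(p)|\le\varepsilon_k$.*

*Proof.* Let $\phi$ be either $G_k(\cdot\,;z)-G_k(\cdot\,;z^k)$ or $G_{k+1}(\cdot\,;z^{k+1})-G_k(\cdot\,;z^k)$. In both cases $|\phi'''|\le4$, by Lemma 4(a).

In the first case, $|\phi|\le\delta_k$ by (7). In the second case, solutions on the $(k+1)$-arms of $0$ restrict to solutions on its $k$-arms. So for each $x$ there is $z(x)\in Z_k$ with $G_{k+1}(x;z^{k+1})=G_k(x;z(x))$, and again $|\phi|\le\delta_k$.

Put $\tau=\delta_k^{1/3}\le\rho$. Taylor's formula at $\pm\tau$ gives
$$2\tau|\phi'(0)|\le2\delta_k+\tfrac43\tau^3,\qquad \tau^2|\phi''(0)|\le4\delta_k+\tfrac43\tau^3 .$$
Hence $|[\phi]|\le6\tau\le\varepsilon_k$, by (C1). ∎

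Suppose now that $|\Psi_k(p)|\le2\varepsilon_k$. For $z\in Z_k$, write $G_k(\cdot\,;z)=T+E$, where $T$ is the Taylor polynomial of degree two at $0$. Lemma 5 gives $|[T]|\le3\varepsilon_k$. By (9), $E'$ is nonnegative and increases with $|x|$ on each side of $0$. Thus, on $J_0$,
$$|T|,\ |T'|\le4\varepsilon_k,\qquad |x|^3/6\le|E(x)|\le\rho\,E'(x).\tag{10}$$

**Proposition 6.** *If all blocks of level less than $k$ are good and $|\Psi_k(p)|\le2\varepsilon_k$, then all blocks of level $k$ are good.*

*Proof.* Take a block of level $k$. Index its sites from its centre, translate positions as above, and fix boundary values $z\in Z_k$. Write $G=G_k(\cdot\,;z)$. Solutions on the block correspond bijectively to zeros in $J_0$ of
$$\tilde G=g-F^--\tilde F^+=G-D .$$
By (5), $\tilde G(-\rho)<0<\tilde G(\rho)$.

Let $x$ be any zero, and put $\Delta=|G(x)|=|D(x,z_+)|$. Lemma 4(b) gives $\Delta\ge K^{-d_k}\ge12\varepsilon_k$. By (10),
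$$E'(x)\ge12|E(x)|\ge12(\Delta-4\varepsilon_k).$$
Using $|\partial_xD|\le\Delta$ at this point, we obtain
$$\tilde G'(x)\ge12(\Delta-4\varepsilon_k)-4\varepsilon_k-\Delta=11\Delta-52\varepsilon_k\ge\varepsilon_k .$$
So $\tilde G$ has positive derivative at every zero, and therefore has exactly one zero.

Let $w$ be a Jacobi field along the resulting solution, with $|w_{\pm L}|\le1$. On each arm, $w$ is determined by its two end values. Hence
$$w_{-1}=\partial_xF^-\,w_0+\partial_zF^-\,w_{-L},\qquad w_1=\partial_x\tilde F^+\,w_0+\partial_z\tilde F^+\,w_L .$$
Equation (2) at the centre becomes
$$\tilde G'(x)\,w_0=\partial_zF^-\,w_{-L}+\partial_z\tilde F^+\,w_L .$$
By (7) and (C1),
$$|w_0|\le\delta_k/\varepsilon_k\le\varepsilon_k\le1/K\le\kappa .$$
Since the arms are good, $|w_j|\le\kappa$ at all other sites of the block as well. ∎

## 6. Choice of the parameter

Define
$$P_0=P,\qquad P_{k+1}=\{p\in P_k:\ |\Psi_k(p)|\le2\varepsilon_k\}.$$
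By induction and Proposition 6, the set $P_k$ is compact, all blocks of level less than $k$ are good for $p\in P_k$, and $\Psi_k$ is defined and continuous on $P_k$.

Let $\mu_p$ be the measure in (AM2) for $V_p$ and $\omega$. For $j=0,1,2$, let $\nu_j(p)$ be the $\mu_p$-measure of the set $\{x\in J_j \bmod 1\}$. By Lemma 1, every $\mu_p$ is supported on the union of these three disjoint closed sets. So $\sum_j\nu_j=1$, and each $\nu_j$ is continuous on $P$, by the weak continuity of $\mu_p$.

**Proposition 7.** *There is $p\in\bigcap_kP_k$ with $\nu_j(p)=\ell_j$ for $j=0,1,2$.*

*Proof.* On $P_{k+1}$ we have $|\Psi_{k+1}-\Psi_k|\le\varepsilon_k$, by Lemma 5. By Tietze's theorem, this difference extends to a continuous map $\Phi_k:P\to\mathbb R^3$ with $|\Phi_k|\le\varepsilon_k$. If $P_{k+1}$ is empty, take $\Phi_k=0$. The map
$$\Psi=\Psi_0+\sum_{k\ge0}\Phi_k$$
is continuous on $P$.

Every zero of $\Psi$ lies in all the sets $P_k$. Indeed, if $\Psi(p)=0$ and $p\in P_k$, then $\Psi_k(p)=-\sum_{j\ge k}\Phi_j(p)$. By (3), this gives $p\in P_{k+1}$.

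Since $U$ vanishes to order four at $0$,
$$[g]=b+(0,2,0)+[Q_p'] .$$
For $k=0$, Lemma 4(a) bounds the first two derivatives of $F^-+F^+$ by $2$. Also $|F^-+F^+|\le1+2\rho$, by (4) with $n=0$. Hence $|\Psi_0(p)-b|\le5$, and $|\Psi(p)-b|\le6$ on $P$.

Let $\operatorname{pr}:\mathbb R\to[-10,10]$ be the nearest-point projection. The continuous map
$$p=(b,c)\ \longmapsto\ \Big(b-\Psi(p),\ \big(\operatorname{pr}(c_j+\nu_j(p)-\ell_j)\big)_{j=0,1,2}\Big)$$
sends $P$ into itself. By Brouwer's theorem it has a fixed point $p$. Then $\Psi(p)=0$, so $p\in\bigcap_kP_k$.

Suppose that $\nu(p)\neq\ell$. Both vectors have sum $1$, so $\nu_i(p)>\ell_i$ and $\nu_j(p)<\ell_j$ for some $i,j$. The fixed-point equations force $c_i=10$ and $c_j=-10$. Lemma 1 then gives $\nu_i(p)=0$, a contradiction. ∎

## 7. Proof of Theorem B

Take $p$ from Proposition 7, and let $h,\mu,M$ be as in (AM2). By Lemma 1, $M$ does not project onto $\mathbb T$, so it is a Cantor set.

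**The minimizer has the prescribed itinerary.** Define $\sigma:\mathbb R\to\mathbb Z$ by $h(\theta)\in J_{\sigma(\theta)}$. This function is nondecreasing and right-continuous, and $\sigma(\theta+1)=\sigma(\theta)+3$. For $j=0,1,2$, the set $\{\sigma=j\}$ is an interval of length $\nu_j(p)=\ell_j$. So $\sigma$ is a translate of $S$. After translating the argument of $h$, we may assume that $\sigma=S$.

The configuration $x_n=h(n\omega)$ is minimizing, and $x_n\in J_{s_n}$ for all $n$. By right-continuity of $h$, the point $\zeta=(x_0,x_0-x_{-1})$ belongs to $\operatorname{supp}\mu=M$.

**It passes through the tangency.** For each $k$, put $z=(x_{-L_k},x_{L_k})\in Z_k$. On each $k$-arm of $0$, the configuration $(x_n)$ is the unique solution with its boundary values. Therefore $G_k(x_0;z)=0$. By (10), $|x_0|^3/6\le4\varepsilon_k$. Letting $k\to\infty$ gives $x_0=0$.

**It carries a sink-source orbit.** Join the fields $\partial_xy_j$ of the two $k$-arms of $0$, evaluated along $(x_n)$. We obtain a sequence $(u^{(k)}_n)_{|n|\le L_k}$ with
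$$u_0^{(k)}=1,\qquad |u_n^{(k)}|\le q^{|n|}.$$
It satisfies (2) for $0<|n|<L_k$. At $n=0$, by Lemma 5,
$$\big|g'(x_0)-u^{(k)}_1-u^{(k)}_{-1}\big|=|G_k'(0;z)|\le3\varepsilon_k .$$
A subsequence therefore converges pointwise to a Jacobi field $u$ on $\mathbb Z$ with $u_0=1$ and $|u_n|\le q^{|n|}$.

Put $v=(u_0,u_0-u_{-1})\neq0$. Then $Df^n(\zeta)v=(u_n,u_n-u_{n-1})$ has norm at most $Cq^{|n|}$. A uniformly hyperbolic set has no nonzero bounded tangent orbit. This proves statement 1.

**The exponent is positive.** Since $\det Df=1$, there is $C'>0$ such that
$$\|Df^n(\zeta)\|=\|Df^n(\zeta)^{-1}\|\ge C'q^{-n}\qquad(n\ge0).$$
Fix $N\ge1$. Cut $[0,n)$ into segments of length $N$, with shorter pieces at the ends, and average over the $N$ possible offsets. Submultiplicativity gives
$$\log\|Df^n(\zeta)\|\le\frac1N\sum_{j=0}^{n-1}\log\|Df^N(f^j\zeta)\|+C_N ,$$
with $C_N$ independent of $n$. By (AM2), $f|_M$ is uniquely ergodic. Dividing by $n$ and letting $n\to\infty$ yields
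$$\log(1/q)\le\frac1N\int\log\|Df^N\|\,d\mu .$$
As $N\to\infty$, the right side tends to $\lambda$. Thus $\lambda\ge\log(1/q)=\frac34\log(\Lambda/2)$. This proves statement 2, and completes the proof of Theorems B and A. ∎

## 8. Consequences

**Pinched Green bundles.** Arnaud [2] shows that the two Green bundles over $M$ are invariant and semicontinuous, and that they coincide on a $G_\delta$ set. She also shows that a vector with bounded orbit lies in both, and that they are transverse $\mu$-almost everywhere when $\lambda>0$.

In our examples they therefore coincide along the dense orbit of $\zeta$, and hence on a residual subset of $M$, while they differ almost everywhere. They form a pinched attractor–repeller pair like those in [11], now produced by the derivative of an analytic area-preserving map. By [2], the set $M$ is $C^1$-regular on a dense $G_\delta$ subset and $C^1$-irregular $\mu$-almost everywhere.

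**Ground states without a phonon gap.** The Hessian of the action at $(x_n)$ is the operator
$$(Hw)_n=(2+V''(x_n))w_n-w_{n+1}-w_{n-1}$$
on $\ell^2(\mathbb Z)$. The field $u$ is an exponentially localized eigenvector with eigenvalue $0$. So, for every irrational mean spacing, an analytic Frenkel–Kontorova chain can have a recurrent ground state with a discontinuous hull function and a positive Lyapunov exponent, but no phonon gap.

The construction uses three wells. It does not decide whether Chirikov's one-harmonic standard map has a non-uniformly hyperbolic Aubry–Mather set.

## References

1. M.-C. Arnaud, *Green bundles and related topics*, Proc. ICM (Hyderabad, 2010), Vol. III, 1653–1679.
2. M.-C. Arnaud, *The link between the shape of the irrational Aubry–Mather sets and their Lyapunov exponents*, Ann. of Math. 174 (2011), 1571–1601.
3. M.-C. Arnaud, P. Berger, *The non-hyperbolicity of irrational invariant curves for twist maps and all that follows*, Rev. Mat. Iberoam. 32 (2016), 1295–1310.
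4. S. Aubry, G. Abramovici, *Chaotic trajectories in the standard map. The concept of anti-integrability*, Physica D 43 (1990), 199–219.
5. S. Aubry, P. Y. Le Daeron, *The discrete Frenkel–Kontorova model and its extensions I*, Physica D 8 (1983), 381–422.
6. S. Aubry, R. S. MacKay, C. Baesens, *Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel–Kontorova models*, Physica D 56 (1992), 123–134.
7. C. Baesens, R. S. MacKay, *Cantori for multiharmonic maps*, Physica D 69 (1993), 59–76.
8. V. Bangert, *Mather sets for twist maps and geodesics on tori*, Dynamics Reported 1 (1988), 1–56.
9. K. Bjerklöv, *Dynamics of the quasi-periodic Schrödinger cocycle at the lowest energy in the spectrum*, Comm. Math. Phys. 272 (2007), 397–442.
10. D. Damanik, D. Lenz, *A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem*, arXiv:math/0403190.
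11. G. Fuhrmann, *Non-smooth saddle-node bifurcations of forced monotone interval maps I: Existence of an SNA*, arXiv:1307.0347.
12. D. Goroff, *Hyperbolic sets for twist maps*, Ergodic Theory Dynam. Systems 5 (1985), 337–339.
13. T. Jäger, *Strange non-chaotic attractors in quasiperiodically forced circle maps*, Comm. Math. Phys. 289 (2009), 253–289.
14. P. Le Calvez, *Les ensembles d'Aubry–Mather d'un difféomorphisme conservatif de l'anneau déviant la verticale sont en général hyperboliques*, C. R. Acad. Sci. Paris 306 (1988), 51–54.
15. J. N. Mather, G. Forni, *Action minimizing orbits in Hamiltonian systems*, Lecture Notes in Math. 1589, Springer, 1994, 92–186.
16. L. Wang, *Jacobi fields and Denjoy dynamics on Aubry–Mather sets*, arXiv:2612.10294.
17. L.-S. Young, *Lyapunov exponents for some quasi-periodic cocycles*, Ergodic Theory Dynam. Systems 17 (1997), 483–504.
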